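\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\allowdisplaybreaks

\begin{document}

\title[Controllability of the compressible Euler equations]{Exact boundary controllability of the compressible Euler equations in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the compressible Euler equations in two and three space dimensions are exactly controllable from the boundary near states of rest, in the class of classical solutions. The initial and final states are small $H^m$ perturbations, $m\geq3$, which may carry vorticity and variable entropy, and no derivative is lost. Part of the boundary may be an impermeable wall, subject to a multiplier condition. When there is no wall, neighborhoods of any two constant states can be joined, whether subsonic, sonic or supersonic. The proof rests on a symmetrizer that gives position-dependent weights to the acoustic waves. It yields a decay estimate that survives Lipschitz perturbations of the coefficients, with which we control potential flows by an iterative scheme. Vorticity and entropy are removed by the return method.
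\end{abstract}
\maketitle

\section{Introduction}

\subsection{General setting}
An inviscid gas fills a bounded region $\Omega\subset\R^d$, $d\in\{2,3\}$, whose boundary consists of a wall $\Sigma$ and an opening $\Gamma$. Its pressure, velocity and entropy $U=(p,u,S)$ obey
\begin{equation}\label{euler}
\frac1{\rho c^2}D_tp+\nabla\cdot u=0,\qquad \rho D_tu+\nabla p=0,\qquad D_tS=0,
\end{equation}
where $D_t=\partial_t+u\cdot\nabla$, together with
\begin{equation}\label{slip}
u\cdot\nu=0
\end{equation}
on the wall. The density $\rho(p,S)>0$ is a smooth function on $(0,\infty)\times\R$ with $c^{-2}:=\partial_p\rho>0$. The isentropic Euler equations and the shallow water equations are special cases. The problem of exact boundary controllability is to find, for given $U_0$ and $U_1$, a solution with $U(0)=U_0$ and $U(T)=U_1$. As is customary for perfect fluids, no condition is written on $\Gamma$, and the control is the trace of the solution there.

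For incompressible fluids this problem was solved by Coron \cite{Coron} in two dimensions, with his return method, and by Glass \cite{Glass3D} in three. For compressible fluids the theory is mostly one-dimensional. Classical solutions were treated by Li and Rao \cite{LiRao} when no characteristic speed vanishes, and by Coron, Glass and Wang \cite{CGW} when one does. For entropy solutions, Bressan and Coclite \cite{BC} found an obstruction for a class of $2\times2$ systems, and Glass \cite{Glass07,Glass14} obtained positive results for the Euler equations.

In several dimensions, Nersisyan \cite{Nersisyan} controlled the compressible Euler system on the torus, approximately and in finite-dimensional projections, by a force acting on the whole fluid. Ervedoza, Glass and Guerrero \cite{EGG} proved local exact controllability of the viscous equations near a uniform flow with nonzero velocity. Zhou and Lei \cite{ZhouLei} and Yao \cite{Yao} treated scalar quasilinear wave equations, which is the type of equation satisfied by an irrotational isentropic flow. For first-order systems, boundary stabilization has been obtained under interior dissipation conditions by Herty and Thein \cite{HT} and, in the quasilinear case, by Yang \cite{Yang}.

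To our knowledge, the exact boundary controllability of \eqref{euler} has remained open for $d\ge2$, even for small perturbations of a gas at rest with control on the whole boundary. There are two obstacles. First, the system linearized at rest leaves vorticity and entropy frozen, so it has infinitely many uncontrollable directions. Second, the system is quasilinear, so a perturbation argument based on constant-coefficient acoustics loses a derivative. This article overcomes both.

\subsection{Main notations}

\subsubsection*{Domains}
We regard $\Omega$ as a part of a closed vessel $\cO$, which is a smooth, bounded, connected open set with outer normal $\nu$. Let $\ell\in C^\infty(\overline\cO)$ be such that $0$ is a regular value of both $\ell$ and $\ell_{|\partial\cO}$. We set
\[
\Omega=\cO\cap\{\ell<0\},\qquad \Sigma=\partial\cO\cap\{\ell<0\},\qquad \Gamma=\cO\cap\{\ell=0\}.
\]
Thus the opening meets the wall transversally. Every smooth bounded domain with $\Gamma=\partial\Omega$ is of this form, with $\cO$ a large ball.

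\subsubsection*{States}
A \emph{constant state} is a constant $(p,u,S)$ with $p>0$. It is a \emph{rest state} if $u=0$.

\subsubsection*{Spaces and norms}
We write $\|\cdot\|_r$ for the norm of $H^r(\cO)$, and
\[
\W^r(T)=\bigcap_{k=0}^rW^{k,\infty}(0,T;H^{r-k}(\cO)),\qquad
\tn{f(t)}_r=\sum_{k=0}^r\|\partial_t^kf(t)\|_{r-k}.
\]
The norm of $\W^r(T)$ is the essential supremum of $\tn{f(t)}_r$. For $k<r$, the function $\partial_t^kf$ is weakly continuous in $H^{r-k}$, so it is defined at every time. For $r\geq2$, $\W^r_\nu(T)$ is the subspace on which $\partial_\nu f=0$. Since $d\le3$,
\begin{equation}\label{product}
H^i\cdot H^j\subset H^k\qquad\text{if } i,j\geq k\geq0\text{ and } i+j\geq k+2 .
\end{equation}
Hence $\tn{\cdot}_r$ satisfies the usual product and composition estimates for $r\geq2$.

\subsection{Main results and techniques}
We make the following hypothesis on the geometry, where $X'$ denotes the Jacobian matrix of $X$.

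\begin{assumption}\label{geom}
There is a vector field $X\in C^\infty(\overline\cO;\R^d)$, tangent to $\partial\cO$, such that $\xi\cdot X'(x)\xi>0$ for all $x\in\overline\Omega$ and $\xi\neq0$.
\end{assumption}

Conditions of this kind were used by Lasiecka, Triggiani and Zhang \cite{LTZ} for linear waves with an uncontrolled Neumann boundary. The assumption always holds if $\Sigma=\emptyset$. It also covers flat walls, conical nozzles and convex bowls; see Subsection \ref{sec:geom}.

\begin{theorem}\label{main}
Let Assumption \ref{geom} hold, let $m\geq3$ be an integer, and let $V_0,V_1$ be rest states. There exist $T_*,\delta>0$ with the following property. Let $T\geq T_*$, and let $U_0,U_1\in H^m(\Omega)$ be compatible on $\Sigma$ in the sense of Definition \ref{defcomp}, with
\[
\|U_0-V_0\|_{H^m(\Omega)}+\|U_1-V_1\|_{H^m(\Omega)}\leq\delta .
\]
Then \eqref{euler} has a solution $U\in C^1([0,T]\times\overline\Omega)\cap L^\infty(0,T;H^m(\Omega))$ that satisfies \eqref{slip} on $\Sigma$, with $U(0)=U_0$ and $U(T)=U_1$.
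\end{theorem}

\begin{theorem}\label{main2}
If $\Omega$ is any smooth bounded domain and $\Gamma=\partial\Omega$, the same conclusion holds for any two constant states $V_0,V_1$.
\end{theorem}

The proof has three parts.
\begin{itemize}
\item Our decay estimate rests on weights analogous to those of the symmetrizer $W_+(x)\Pi_+^T\Pi_++W_-(x)\Pi_-^T\Pi_-$ used on an interval by Bocchi, He and Vergara-Hermosilla \cite{BHV}, where $\Pi_\pm$ project on the right-going and left-going waves. They choose the two weights so that both endpoints become dissipative, and then run a quasilinear iteration without loss of derivatives. We give the sound waves traveling in the directions $\pm n$ the weights
\[
W_\pm=1\mp\kappa X(x)\cdot n .
\]
By Assumption \ref{geom}, these are unchanged by reflection at the wall and decrease along rays in $\Omega$. The gain is therefore in the interior, as for the one-dimensional Lyapunov functions of \cite{CBA}, and the resulting quadratic form is a multiplier in the sense of Morawetz \cite{Morawetz}. We obtain exponential decay for a damped problem, uniformly for coefficients close to constants in the Lipschitz norm.

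\item We apply Russell's principle \cite{Russell}, which alternates forward and backward damped problems, with frozen coefficients. A related idea appears in \cite{ZhouLei}. This brings potential flows exactly to rest. The same decay estimate turns the incompressible return flow of Coron and Glass into a slow compressible flow that carries every particle out of $\Omega$.

\item We follow this flow and, at finitely many times, erase outside $\Omega$ the entropy perturbation and the non-potential part of the velocity. We measure the latter by the impulse variable \cite{Oseledets}. Unlike the vorticity, it obeys no divergence constraint, and it also records circulations.
\end{itemize}

\begin{remark}
A restriction on the data is unavoidable for classical solutions, since a large datum can form a shock before any signal from $\Gamma$ arrives. Some geometric hypothesis is also needed: on a component of $\partial\Omega$ made only of wall, the range of $S$ is conserved. We do not determine the optimal time, nor whether Assumption \ref{geom} can be weakened to the ray condition of \cite{BLR} together with the absence of such components.
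\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:vessel} collects what we need about the Euler equations in $\cO$ and splits the velocity into a potential part and an impulse. In Section \ref{sec:pot} we construct the symmetrizer, control potential flows and build the return flow. In Section \ref{sec:full} we remove vorticity and entropy and prove the two theorems. Two technical lemmas are proved in the Appendix.

\section{The Euler equations in the closed vessel}\label{sec:vessel}

Until Subsection \ref{sec:proofs} we fix a rest state $U_*=(p_*,0,S_*)$. After rescaling time we may assume that its sound speed is $1$. All the states considered will be so close to $U_*$ that $|u|+c\leq2$.

\subsection{The geometric assumption}\label{sec:geom}
In Assumption \ref{geom} it suffices to have tangency near $\overline\Sigma$, since $X$ can then be cut off away from $\overline\Omega$. The field $x-x_0$ therefore works if $\Sigma=\emptyset$. It also works if $\partial\cO$ coincides near $\overline\Sigma$ with a hyperplane through $x_0$ or a cone with vertex $x_0$.

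Suppose next that $\cO$ is convex and that $(x-x_0)\cdot\nu<0$ on $\overline\Sigma$ for some $x_0$. An example is a spherical bowl smaller than a hemisphere. The following construction is in the spirit of \cite{LTZ}. Let $r$ be the distance to $\partial\cO$, and extend the normal by $\nu=-\nabla r$, so that $\nu'\geq0$. Take a smooth $g$ with $g^2=-(x-x_0)\cdot\nu$ on $\partial\cO$ near $\overline\Sigma$, and a nonincreasing cutoff $\chi$ with small support and $\chi(0)=1$. Then
\[
X=x-x_0+g^2e^{-\lambda r}\chi(r)\nu
\]
is tangent near $\overline\Sigma$. Completing a square gives $\xi\cdot X'\xi\geq(1-|\nabla g|^2/\lambda)|\xi|^2$, which is positive for large $\lambda$.

From now on Assumption \ref{geom} holds. Multiplying $\ell$ and $X$ by large constants, we arrange that $[0,6]$ contains no critical value of $\ell$ or $\ell_{|\partial\cO}$, and that $\xi\cdot X'\xi\geq2|\xi|^2$ on $\{\ell\leq6\}$. The tangential divergence of $X$ has zero mean on each component of $\partial\cO$. Hence
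\begin{equation}\label{components}
\text{every component of $\partial\cO$ meets }\{\ell>6\}.
\end{equation}
Fix a smooth $a:\overline\cO\to[0,1]$ with $a=0$ on $\{\ell\leq5\}$ and $a=1$ on $\{\ell\geq6\}$. For some $C_0>0$,
\begin{equation}\label{expand}
\xi\cdot X'\xi\geq(2-C_0a)|\xi|^2\qquad\text{in }\overline\cO .
\end{equation}
We also set $\Lambda=\max|\nabla\ell|$.

\subsection{Compatibility conditions and local theory}
Write \eqref{euler} as $\partial_tU+\sum_jA_j(U)\partial_jU=0$. Repeated differentiation expresses $\partial_t^kU$ through the space derivatives of $U$ of order at most $k$. We denote this expression by $U^{[k]}=(p^{[k]},u^{[k]},S^{[k]})$. By \eqref{product}, for $k\le m$ the map $U\mapsto U^{[k]}$ is Lipschitz from a ball around $U_*$ in $H^m$ to $H^{m-k}$.

\begin{definition}\label{defcomp}
A state $U\in H^m$ is compatible (at order $m$) on an open part of $\partial\cO$ if $u^{[k]}\cdot\nu=0$ there for $0\leq k\leq m-1$. If no part is specified, all of $\partial\cO$ is meant.
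\end{definition}

These conditions are necessary for the existence of a solution in $\W^m$. The next lemma restores them without creating vorticity or entropy.

\begin{lemma}\label{restore}
For each $m\geq3$ there is a Lipschitz map $\mathcal R_m$, from a ball around $U_*$ in $H^m(\cO)$ to $H^m(\cO)$, with the following properties.
\begin{enumerate}
\item $\mathcal R_mU$ is compatible, and $\mathcal R_mU=U$ if $U$ is compatible.
\item $\mathcal R_mU-U$ has the form $(p',\nabla\psi',0)$.
\item If $s\in[0,5]$ and $U$ is compatible on $\partial\cO\cap\{\ell<s\}$, then $\mathcal R_mU=U$ in $\{\ell<s\}$.
\end{enumerate}
\end{lemma}

We use Schochet's local existence theorem \cite{Schochet}. It states that for $m\geq3$ and a compatible datum in $H^m(\cO)$ with positive pressure, the problem \eqref{euler}--\eqref{slip} in $\cO$ has a unique solution in $\bigcap_kC^k([0,T];H^{m-k})$, where $T>0$ depends only on the norm of the datum and on a compact set of states containing its values. We need the following quantitative form.

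\begin{lemma}\label{local}
For each $m\geq3$ there are $\epsilon_m,C>0$ with the following properties.
\begin{enumerate}
\item A compatible datum with $\|U(0)-U_*\|_m\leq\epsilon_m$ generates a solution on $[0,3]$, and $\|U-U_*\|_{\W^m(3)}\leq C\|U(0)-U_*\|_m$.
\item If $\widehat U$ is another such solution and $\|\widehat U-U_*\|_{\W^{m+1}(3)}\leq1$, then
\[
\|U-\widehat U\|_{\W^m(3)}\leq C\|U(0)-\widehat U(0)\|_m .
\]
\end{enumerate}
\end{lemma}

Both lemmas are proved in the Appendix. We shall also use finite speed of propagation. If two $C^1$ solutions of \eqref{euler}--\eqref{slip} in $\{\ell<5\}$ agree at time $t_0$, then for $t\geq t_0$ they agree in
\begin{equation}\label{cone}
\{\ell<5-2\Lambda(t-t_0)\}.
\end{equation}
This follows from the $L^2$ estimate for their difference with the weight $(5-\ell-2\Lambda(t-t_0))_+^2$, because $|u|+c\leq2$.

\subsection{Reformulation with a potential and an impulse}
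Let $h(p)=\int_{p_*}^p\rho(p',S_*)^{-1}dp'$. Given a solution $U$ in $\cO$, let $\phi$ solve
\begin{equation}\label{weber}
D_t\phi=\tfrac12|u|^2-h(p)
\end{equation}
with an initial value in $H^m$. No boundary condition is needed, since $u$ is tangent to $\partial\cO$. Taking the gradient of \eqref{weber}, we find that the \emph{impulse} $\alpha=u-\nabla\phi\in H^{m-1}$ satisfies
\begin{equation}\label{impulse}
D_t\alpha_i+\sum_j(\partial_iu_j)\alpha_j=\Big(\frac1{\rho(p,S_*)}-\frac1{\rho(p,S)}\Big)\partial_ip .
\end{equation}
The function $\alpha$ is continuous, and \eqref{impulse} is a linear ODE along each particle path. Therefore
\begin{equation}\label{clean}
\text{a particle at which $S=S_*$ and $\alpha=0$ keeps both properties.}
\end{equation}

We call a state \emph{potential} if $S\equiv S_*$ and $u$ is a gradient. By \eqref{weber} and \eqref{clean}, a potential datum generates a solution of the form
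\[
U[\phi]:=\big(h^{-1}(-\partial_t\phi-\tfrac12|\nabla\phi|^2),\ \nabla\phi,\ S_*\big).
\]
Conversely, $U[\phi]$ always satisfies the last two equations of \eqref{euler}. It satisfies the first one exactly where $L_\phi\phi=0$. Here
\begin{equation}\label{defL}
L_\varphi\psi=\partial_t^2\psi+2v\cdot\nabla\partial_t\psi+(v\otimes v):\nabla^2\psi-c^2\Delta\psi ,
\end{equation}
with $v=\nabla\varphi$ and $c$ the sound speed of $U[\varphi]$. The wall condition becomes $\partial_\nu\phi=0$.

\section{Control of potential flows}\label{sec:pot}

\subsection{A weighted symmetrizer for the linear problem}
We introduce the operators
\[
P^\pm_\varphi\psi=L_\varphi\psi+a(\pm\partial_t\psi+\psi),
\]
which coincide with $L_\varphi$ in $\{\ell<5\}$. The constants in this subsection do not depend on $T$.

\begin{proposition}\label{decay}
There are $\delta_0,\gamma,C>0$ with the following property. Let $\varphi\in\W^4_\nu(T)$ have norm at most $\delta_0$, and let $\psi\in\W^2_\nu(T)$ vanish near $t=0$. Then, for $0\leq\lambda\leq\gamma$,
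\begin{equation}\label{low}
\|e^{\lambda t}\psi\|_{\W^1(T)}\leq C\|e^{\lambda t}P^+_\varphi\psi\|_{\W^0(T)}.
\end{equation}
\end{proposition}

\begin{proof}
Set $F=P^+_\varphi\psi$, $N=\tn{\psi}_1$ and $D=\partial_t+v\cdot\nabla$. Steps 1 and 2 do not use that $\psi$ vanishes near $t=0$.

\smallskip\noindent\textbf{Step 1: The symmetrizer.}
The pair $(v,c-1)$ is $O(\delta_0)$ in $W^{1,\infty}((0,T)\times\cO)$. Thus
\begin{equation}\label{divform}
D^2\psi-\nabla\cdot(c^2\nabla\psi)+a(D\psi+\psi)=F+O(\delta_0)|\nabla\psi| .
\end{equation}
Put $b=\frac12\nabla\cdot X-1+C_0a$ and
\[
E=\frac12\int_\cO\big(|D\psi|^2+c^2|\nabla\psi|^2+a\psi^2\big),\qquad
M=\int_\cO D\psi\,(X\cdot\nabla\psi+b\psi).
\]
Since $a\not\equiv0$, Poincar\'e's inequality shows that $E$ is equivalent to $N^2$. The same holds for $\mathcal E=E+\kappa M$ if $\kappa>0$ is small. The principal part of $2\mathcal E$ is the quadratic form in $(D\psi,\nabla\psi)$ with matrix
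\[
\begin{pmatrix}1&\kappa X^T\\ \kappa X&c^2I\end{pmatrix}.
\]
When $c=1$, its values on the unit acoustic eigenvectors $(1,\mp n)/\sqrt2$ are the weights $W_\pm$ of the Introduction.

Because $v\cdot\nu=0$, we have $\frac d{dt}\int f=\int(Df+f\nabla\cdot v)$. Moreover $[D,\nabla]=O(\delta_0)\nabla$. Integration by parts produces no boundary term, since $\partial_\nu\psi=0$ and $X\cdot\nu=0$. Writing $R$ for any term that is $O(\delta_0N^2+\|F\|_0N)$, we obtain
\begin{align*}
\dot E&=-\int a|D\psi|^2+R,\\
\dot M&=\int\big(b-\tfrac12\nabla\cdot X\big)\big(|D\psi|^2-|\nabla\psi|^2\big)-\int\nabla\psi\cdot X'\nabla\psi\\
&\qquad-\int\psi\,\nabla b\cdot\nabla\psi-\int a(D\psi+\psi)(X\cdot\nabla\psi+b\psi)+R .
\end{align*}
By \eqref{expand} and the choice of $b$, the first line of $\dot M$ is at most
\[
-\int\big(|D\psi|^2+|\nabla\psi|^2\big)+C_0\int a|D\psi|^2.
\]
Young's inequality then gives
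\[
\dot M\leq-\frac12\int\big(|D\psi|^2+|\nabla\psi|^2\big)+C\int a|D\psi|^2+C\|\psi\|_0^2+R .
\]
Choose $\kappa$ with $C\kappa\leq1$, and then $\delta_0$ small. For some $\gamma_0>0$,
\begin{equation}\label{lyap}
\dot{\mathcal E}+\gamma_0\mathcal E\leq C\big(\|\psi\|_0^2+\|F\|_0^2\big).
\end{equation}

\smallskip\noindent\textbf{Step 2: Removal of the lower-order term.}
For $\varphi=0$ and $F=0$, the Neumann problem generates a contraction semigroup $e^{t\mathcal A}$ on $H^1\times L^2$, normed by $E^{1/2}$. Its generator has compact resolvent.

The generator has no imaginary eigenvalue. Indeed, $-\Delta+a$ is positive, which excludes $0$. An eigenfunction for $i\omega\neq0$ satisfies $a\psi=0$ by the energy identity. It therefore solves $-\Delta\psi=\omega^2\psi$ and vanishes on an open set, so it is zero by analyticity. By LaSalle's principle $e^{t\mathcal A}\to0$ strongly. The same is true of the adjoint semigroup, which is conjugate to it by $(\psi,\partial_t\psi)\mapsto(\psi,-\partial_t\psi)$. The map $\mathcal K:(\psi,\partial_t\psi)\mapsto\psi\in L^2$ is compact, so
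\[
\mu(t):=\|\mathcal Ke^{t\mathcal A}\|=\|e^{t\mathcal A^*}\mathcal K^*\|\longrightarrow0\qquad(t\to\infty).
\]

We claim that, for $T_0$ large, there are $\delta_0$ and $C_1$ such that
\begin{equation}\label{half}
N(t+T_0)\leq\tfrac12N(t)+C_1\|F\|_{L^\infty(t,t+T_0;L^2)} .
\end{equation}
If not, after translating time and normalizing, we find $\varphi_n\to0$ in $\W^4(T_0)$ and $\psi_n$ with $N_n(T_0)=1$, $N_n(0)\leq2$ and $F_n\to0$ in $\W^0(T_0)$. By the identity for $\dot E$, the sequence $\psi_n$ is bounded in $\W^1(T_0)$. A subsequence thus converges in $C([0,T_0];L^2)$ to some $\psi$.

Passing to the limit in the weak form of \eqref{divform} shows that $\psi$ is a finite-energy solution of the problem with $\varphi=0$ and $F=0$. Its initial data are the weak limit of those of $\psi_n$, so $\|\psi(t)\|_0\leq C\mu(t)$. We integrate \eqref{lyap} for $\psi_n$ and let $n\to\infty$. This gives
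\[
1\leq Ce^{-\gamma_0T_0}+C\int_0^{T_0}e^{-\gamma_0(T_0-t)}\mu(t)^2\,dt ,
\]
with $C$ independent of $T_0$. This is false for large $T_0$, and \eqref{half} follows.

\smallskip\noindent\textbf{Step 3: Conclusion.}
Define $\gamma$ by $e^{\gamma T_0}=4/3$. We iterate \eqref{half} from $N(0)=0$, and use the identity for $\dot E$ on the last, incomplete interval. Summing the geometric series gives \eqref{low}.
\end{proof}

\begin{proposition}\label{linear}
For each $m\geq3$ there are $\delta_m\in(0,\delta_0]$ and $C>0$ with the following property. Let $T\geq1$, let $\varphi\in\W_\nu^{m+1}(T)$ have norm at most $\delta_m$, and let $F\in\W^m(T)$ vanish near $t=0$. There is a unique $\psi\in\W^{m+1}_\nu(T)$ that vanishes near $t=0$ and solves $P^+_\varphi\psi=F$. For $0\leq\lambda\leq\gamma$,
\begin{equation}\label{high}
\|e^{\lambda t}\psi\|_{\W^{m+1}(T)}\leq C\|e^{\lambda t}F\|_{\W^m(T)} .
\end{equation}
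If $F=0$ on $(0,t_0)$, then $\psi=0$ there.
\end{proposition}

\begin{proof}
Uniqueness and the last assertion follow from \eqref{low}.

Assume first that $\varphi$ and $F$ are smooth. Since $v\cdot\nu=0$, the condition $\partial_\nu\psi=0$ is the conormal condition for the hyperbolic operator $L_\varphi$. The existence of a smooth solution vanishing in the past is then classical. It follows from Galerkin's method, time differentiation and elliptic regularity; see \cite{Ikawa}.

The coefficients of $L_\varphi-L_0$ are $O(\delta_m)$ in $\W^m$. For $k\leq m$, each term of $[\partial_t^k,L_\varphi]\psi$ is the product of a factor in $H^{m-j}$ and a factor in $H^{j-1}$, for some $1\leq j\leq k$. By \eqref{product},
\[
\|[\partial_t^k,L_\varphi]\psi\|_0+\tn{(L_\varphi-L_0)\psi}_{m-1}\leq C\delta_m\tn{\psi}_{m+1}.
\]
The functions $\partial_t^k\psi$ satisfy the Neumann condition, so \eqref{low} yields
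\begin{equation}\label{timeder}
\sum_{k\leq m}\|e^{\lambda t}\partial_t^k\psi\|_{\W^1}\leq C\|e^{\lambda t}F\|_{\W^m}+C\delta_m\|e^{\lambda t}\psi\|_{\W^{m+1}} .
\end{equation}
To recover the space derivatives, write
\[
\Delta\psi=\partial_t^2\psi+a(\partial_t\psi+\psi)+(L_\varphi-L_0)\psi-F .
\]
For $k+j\leq m-1$, the elliptic estimate for the Neumann problem gives
\[
\|\partial_t^k\psi\|_{j+2}\leq C\sum_{i=0}^2\|\partial_t^{k+i}\psi\|_j+C\tn F_{m-1}+C\delta_m\tn\psi_{m+1}.
\]
By induction on $j$, the left-hand side of \eqref{high} is bounded by a multiple of the right-hand side of \eqref{timeder}. For small $\delta_m$ this proves \eqref{high}.

In the general case, we extend $\varphi$ and $F$ in time and mollify them in time. We then approximate them in space by smooth functions, keeping the Neumann condition for $\varphi$. This increases the norms by at most a fixed factor. After decreasing $\delta_m$ by that factor, the corresponding solutions satisfy \eqref{high} uniformly. A weak-$*$ limit is the required solution.
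\end{proof}

Replacing $(\varphi,\psi)(t)$ by $(-\varphi,\psi)(T-t)$ exchanges $P^+$ and $P^-$. Both propositions therefore hold for $P^-_\varphi$, for functions vanishing near $t=T$, with the weight $e^{\lambda(T-t)}$.

\subsection{Steering a potential flow to rest}

\begin{proposition}\label{null}
For each $m\geq3$ there are $T,\epsilon_*>0$ with the following property. For every compatible potential state $U_0$ with $\|U_0-U_*\|_m\leq\epsilon_*$, there is $\phi\in\W^{m+1}_\nu(T)$ such that
\[
U[\phi](0)=U_0,\qquad L_\phi\phi=0\ \text{ in }\{\ell<5\},\qquad \phi=0\ \text{ for }t\geq T-1 .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: The iterative scheme.}
Put $\epsilon=\|U_0-U_*\|_m$. By Lemma \ref{local}, the uncontrolled solution exists on $[0,3]$. It equals $U[\phi^f]$, where $\phi^f(0)$ has zero mean and $\|\phi^f\|_{\W^{m+1}(3)}\leq C\epsilon$.

The time $T\geq6$ will be fixed in Step 2. Let $\beta$ be smooth, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$. Define
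\[
\chi_+(t)=1-\beta(t-T+2),\qquad \chi_-(t)=\beta(t-2),
\]
and
\[
\mathcal B=\big\{\varphi\in\W^{m+1}_\nu(T):\ \|\varphi\|_{\W^{m+1}(T)}\leq\delta_m,\ \varphi=\phi^f\text{ on }[0,2]\big\}.
\]
For small $\epsilon$, this set contains $(1-\chi_-)\phi^f$. By weak-$*$ compactness it is complete for the distance of $\W^1(T)$. For a function $\chi(t)$ we have
\begin{equation}\label{comm}
[L_\varphi,\chi]\psi=\chi''\psi+2\chi'(\partial_t\psi+\nabla\varphi\cdot\nabla\psi).
\end{equation}
This expression involves only first derivatives of $\varphi$ and $\psi$, which is why no derivative is lost below. We start from
\[
F_0=[L_{\phi^f},\beta]\phi^f+(1-\chi_-)\,a\,(\partial_t+1)(\beta\phi^f).
\]
It is supported in $0<t<3$, and $\|F_0\|_{\W^m}\leq C\epsilon$.

Given $\varphi\in\mathcal B$, we define $\psi_n$ and $F_{n+1}$ for $n\geq0$ by
\begin{equation}\label{pingpong}
P^\pm_\varphi\psi_n=F_n,\qquad F_{n+1}=-[L_\varphi,\chi_\pm]\psi_n .
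\end{equation}
For even $n$ the sign is $+$ and we solve forward in time. For odd $n$ the sign is $-$ and we solve backward. Thus $F_n$ is supported in $[T-2,T-1]$ for odd $n$, and in $[2,3]$ for even $n\geq2$. We set
\[
\mathcal T\varphi=(1-\beta)\phi^f+\sum_{n\text{ even}}\chi_+\psi_n+\sum_{n\text{ odd}}\chi_-\psi_n .
\]

\smallskip\noindent\textbf{Step 2: Bound in the high norm.}
The time supports of $F_n$ and $F_{n+1}$ are at least $T-5$ apart. By \eqref{high} and \eqref{comm},
\[
\|F_{n+1}\|_{\W^m}\leq Ce^{-\gamma(T-5)}\|F_n\|_{\W^m},
\]
with $C$ independent of $T$. We fix $T$ so that this factor, and the analogous factor given by \eqref{low}, are at most $1/2$. Then
\begin{equation}\label{geomser}
\|\psi_n\|_{\W^{m+1}}\leq C2^{-n}\epsilon,\qquad \|\mathcal T\varphi\|_{\W^{m+1}}\leq C\epsilon .
\end{equation}

On $[0,2]$ the terms with $n\geq1$ vanish, and $\psi_0=\beta\phi^f$ by uniqueness. Hence $\mathcal T\varphi=\phi^f$ there, and $\mathcal T$ maps $\mathcal B$ into itself for small $\epsilon$. All the terms vanish for $t\geq T-1$.

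In $\{\ell<5\}$ we have $L_\varphi(\chi_\pm\psi_n)=F_n-F_{n+1}$, because $\chi_\pm=1$ on the support of $F_n$. Summing gives $L_\varphi\mathcal T\varphi=F_0=0$ in this region for $t\geq1$. For $t\leq2$ we have $L_\varphi\mathcal T\varphi=L_{\phi^f}\phi^f=0$. A fixed point of $\mathcal T$ therefore has all the required properties.

\smallskip\noindent\textbf{Step 3: Contraction in the low norm.}
Let $\varphi,\tilde\varphi\in\mathcal B$, and put $\varkappa=\|\varphi-\tilde\varphi\|_{\W^1}$ and $f_n=\|F_n-\tilde F_n\|_{\W^0}$. Then
\[
P^\pm_\varphi(\psi_n-\tilde\psi_n)=F_n-\tilde F_n+(L_{\tilde\varphi}-L_\varphi)\tilde\psi_n .
\]
By \eqref{geomser}, the first and second derivatives of $\tilde\psi_n$ are $O(2^{-n}\epsilon)$ in $L^\infty$. The last term is thus $O(2^{-n}\epsilon\varkappa)$ in $\W^0$. Now \eqref{low}, \eqref{comm} and the choice of $T$ give
\[
\|\psi_n-\tilde\psi_n\|_{\W^1}\leq C(f_n+2^{-n}\epsilon\varkappa),\qquad
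f_{n+1}\leq\tfrac12f_n+C2^{-n}\epsilon\varkappa .
\]
Since $f_0=0$, summing over $n$ yields $\|\mathcal T\varphi-\mathcal T\tilde\varphi\|_{\W^1}\leq C\epsilon\varkappa$. For small $\epsilon$, the map $\mathcal T$ is a contraction.
\end{proof}

\subsection{A compressible return flow}
The following lemma is essentially due to Coron \cite{Coron} and Glass \cite{Glass3D}. We include a proof in our setting.

\begin{lemma}\label{flush}
There is $\theta\in C_c^\infty((0,1)\times\overline\cO)$ such that $\partial_\nu\theta=0$, $\Delta\theta=0$ in $\{\ell<6\}$, and every trajectory of $\nabla\theta$ in $\overline\cO$ visits $\{\ell>6\}$ during $[0,1]$.
\end{lemma}

\begin{proof}
Fix a ball $B\Subset\cO\cap\{\ell>6\}$. Let $\mathcal N$ be the space of $\vartheta\in C^\infty(\overline\cO)$ with $\partial_\nu\vartheta=0$. Let $\mathcal H\subset\mathcal N$ consist of those $\vartheta$ for which $\Delta\vartheta$ is supported in $B$. Let $T_x$ denote $\R^d$ if $x\in\cO$, and the tangent space to $\partial\cO$ if $x\in\partial\cO$. We claim that $\{\nabla\vartheta(x):\vartheta\in\mathcal H\}=T_x$.

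Suppose that $\xi\in T_x$ is orthogonal to this space. On $\mathcal N$ we have $|\nabla\vartheta(x)|\leq C\|\Delta\vartheta\|_{L^4}$. Hence there is $k\in L^{4/3}(\cO)$ with
\[
\xi\cdot\nabla\vartheta(x)=\int_\cO k\,\Delta\vartheta\qquad(\vartheta\in\mathcal N).
\]
In particular $k$ is harmonic in the connected set $\cO\setminus\{x\}$. As $\vartheta$ ranges over $\mathcal H$, $\Delta\vartheta$ ranges over all functions in $C_c^\infty(B)$ with zero mean. So $k$ is constant in $B$, and therefore almost everywhere in $\cO$. It follows that $\xi\cdot\nabla\vartheta(x)=0$ for all $\vartheta\in\mathcal N$, and $\xi=0$. This proves the claim.

Consider the group generated by the flows of the fields $\nabla\vartheta$, $\vartheta\in\mathcal H$. By the claim and the inverse function theorem, its orbits are open in $\cO$ or in $\partial\cO$. It thus acts transitively on $\cO$ and on each component of $\partial\cO$. By \eqref{components} and compactness, there are elements $g_1,\dots,g_J$ of the group such that the sets $g_j^{-1}(\{\ell>6\})$ cover $\overline\cO$. We run $g_1,g_1^{-1},\dots,g_J,g_J^{-1}$ in succession, performing each elementary flow with a smooth compactly supported speed in its own subinterval of $(0,1)$. This defines $\theta$.
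\end{proof}

\begin{proposition}\label{return}
Let $m\geq3$. For every small $\eta>0$ there is $\bar\phi\in\W^{m+2}_\nu(1/\eta)$, vanishing near $t=0$, such that $\bar U=U[\bar\phi]$ has the following properties.
\begin{enumerate}
\item $\|\bar U-U_*\|_{\W^{m+1}(1/\eta)}\leq C\eta$, with $C$ independent of $\eta$.
\item $\bar U$ solves \eqref{euler} in $\{\ell<5\}$.
\item Every trajectory of $\bar u=\nabla\bar\phi$ visits $\{\ell>5\}$ during $[0,1/\eta]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\phi^\eta(t,x)=\eta\,\theta(\eta t,x)$. Given $\tilde\psi\in\W_\nu^{m+2}(1/\eta)$ of norm at most $\eta^2$, set $\varphi=\phi^\eta+\tilde\psi$ and $v=\nabla\varphi$. We solve forward in time
\[
P^+_\varphi\psi=-\partial_t^2\phi^\eta-2v\cdot\nabla\partial_t\phi^\eta-(v\otimes v):\nabla^2\phi^\eta .
\]
The right-hand side vanishes near $t=0$ and is $O(\eta^3)$ in $\W^{m+1}$. We apply Proposition \ref{linear} at order $m+1$ with $\lambda=0$. Since its constant does not depend on the length of the time interval,
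\[
\|\psi\|_{\W^{m+2}}\leq C\eta^3\leq\eta^2 .
\]
Subtracting the equations for two choices of $\tilde\psi$ and using \eqref{low} with $\lambda=0$, we find that $\tilde\psi\mapsto\psi$ is Lipschitz in $\W^1$ with constant $C\eta^2$.

Let $\psi$ be the fixed point, and set $\bar\phi=\phi^\eta+\psi$. Then (1) holds. By \eqref{defL},
\[
L_{\bar\phi}\bar\phi=-c^2\Delta\phi^\eta-a(\partial_t\psi+\psi),
\]
which proves (2). In the time variable $s=\eta t$, the trajectories of $\bar u$ solve $dx/ds=\nabla\theta(s,x)+O(\eta)$ on $[0,1]$. They remain within $O(\eta)$ of those of $\nabla\theta$, and (3) follows from Lemma \ref{flush}.
\end{proof}

\section{Control of flows with vorticity and entropy}\label{sec:full}

We say that a state on $\Omega$ \emph{can be steered} to another if they are joined by a solution of \eqref{euler} in $\Omega$ that satisfies \eqref{slip} on $\Sigma$ and belongs to the space $\W^m$ over $\Omega$. Such a solution is $C^1$, by interpolation, Sobolev embedding and the equation. Solutions can be concatenated, because the equation determines their time derivatives at the junction.

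\subsection{Steering to a rest state}

\begin{proposition}\label{torest}
For each $m\geq3$ there are $T,\delta>0$ such that every $U_0\in H^m(\Omega)$ that is compatible on $\Sigma$ and satisfies $\|U_0-U_*\|_{H^m(\Omega)}\leq\delta$ can be steered to $U_*$ in time $T$.
\end{proposition}

\begin{proof}
We construct a solution in $\cO$ with finitely many jumps in time, all of which vanish in $\Omega$. We choose $\eta$ first and $\delta$ afterwards.

\smallskip\noindent\textbf{Step 1: A reference solution with jumps.}
Let $\bar U$ be given by Proposition \ref{return}. Take a subdivision $0=t_0<\dots<t_N=1/\eta$ with steps at most $\min(1,1/(2\Lambda))$, and set
\[
Z_k=\mathcal R_{m+1}\bar U(t_k).
\]
The state $\bar U(t_k)$ is compatible at order $m+1$ on $\partial\cO\cap\{\ell<5\}$, since $\bar U$ solves the equations in $\{\ell<5\}$. By Lemma \ref{restore}, $Z_k$ is a compatible potential state, equal to $\bar U(t_k)$ in $\{\ell<5\}$. Moreover $Z_0=U_*$ and $\|Z_k-U_*\|_{m+1}\leq C\eta$, with $C$ independent of $k$ and $\eta$.

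Let $\widehat U_k$ be the solution of \eqref{euler}--\eqref{slip} in $\cO$ with $\widehat U_k(t_k)=Z_k$. By Lemma \ref{local} at order $m+1$, it lies within $C\eta$ of $U_*$ in $\W^{m+1}$. We now fix $\eta$ so small that $C\eta\leq\frac12\min(1,\epsilon_m,\epsilon_*)$ and that the $Z_k$ lie in the interior of the ball on which $\mathcal R_m$ is defined.

The solution $\widehat U_k$ is potential. By \eqref{cone},
\begin{equation}\label{agree}
\widehat U_k=\bar U\qquad\text{in }[t_k,t_{k+1}]\times\{\ell<4\}.
\end{equation}
For $1\le k\le N$, the jump $J_k=Z_k-\widehat U_{k-1}(t_k)$ therefore vanishes in $\Omega$ and has the form $(p',\nabla\psi',0)$.

\smallskip\noindent\textbf{Step 2: Construction of the controlled solution.}
We extend $U_0-U_*$ to $\cO$ by a bounded extension operator, add $U_*$, and apply $\mathcal R_m$. This gives a compatible state $U(t_0^+)$ that equals $U_0$ in $\Omega$. We take $\alpha(t_0^+)=u(t_0^+)$.

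Suppose inductively that $U(t_k^+)$ is compatible and that $(u-\alpha)(t_k^+)$ is a gradient. Put
\[
e_k=\|U(t_k^+)-Z_k\|_m+\|\alpha(t_k^+)\|_{m-1},
\]
so that $e_0\leq C\delta$. If $k<N$ and $e_k$ is small, we solve \eqref{euler}--\eqref{slip} and \eqref{weber} in $\cO$ on $[t_k,t_{k+1}]$. Denote the values at $t_{k+1}$ by $U^-=(p^-,u^-,S^-)$ and $\alpha^-$.

The reference $\widehat U_k$ has entropy $S_*$ and no vorticity, and $\operatorname{curl}\alpha=\operatorname{curl}u$. Hence Lemma \ref{local}(2) and the $H^{m-1}$ estimate for the transport equation \eqref{impulse} give
\begin{equation}\label{minus}
\|U^--\widehat U_k(t_{k+1})\|_m+\|S^--S_*\|_m+\|\alpha^-\|_{m-1}+\|\operatorname{curl}\alpha^-\|_{m-1}\leq Ce_k .
\end{equation}

Fix smooth cutoffs $\zeta$ and $\tilde\zeta$ such that
\[
\zeta=0\text{ on }\{\ell\leq1\},\quad \zeta=1\text{ on }\{\ell\geq2\},\qquad
\tilde\zeta=0\text{ on }\{\ell\leq0\},\quad \tilde\zeta=1\text{ on }\{\ell\geq1\}.
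\]
We would like to subtract $\zeta\alpha^-$ from the velocity, but this field is only in $H^{m-1}$. The missing derivative is recovered by removing a gradient. Take the Helmholtz decomposition
\[
\zeta\alpha^-=z+\nabla g,\qquad \nabla\cdot z=0,\quad z\cdot\nu=0,\quad\int_\cO g=0 .
\]
By \eqref{minus}, both $\zeta\alpha^-$ and its curl are $O(e_k)$ in $H^{m-1}$. The Neumann estimate and the div--curl estimate \eqref{divcurl} give $\|g\|_m+\|z\|_m\leq Ce_k$. The field
\[
w=\zeta\alpha^--\nabla(\tilde\zeta g)=\tilde\zeta z-g\nabla\tilde\zeta
\]
therefore vanishes in $\Omega$ and satisfies $\|w\|_m\leq Ce_k$. We define
\begin{equation}\label{reset}
U(t_{k+1}^+)=\mathcal R_m\Big(U^-+J_{k+1}-\big(0,\,w,\,\zeta(S^--S_*)\big)\Big),\qquad
\alpha(t_{k+1}^+)=(1-\zeta)\alpha^- .
\end{equation}

The argument of $\mathcal R_m$ equals $U^-$ in $\Omega$, so it is compatible on $\Sigma$. By Lemma \ref{restore}(3), $U(t_{k+1}^+)=U^-$ in $\Omega$. By Lemma \ref{restore}(2), $(u-\alpha)(t_{k+1}^+)$ is again a gradient, and $S-S_*$ has been multiplied by $1-\zeta$.

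The argument of $\mathcal R_m$ lies within $Ce_k$ of $Z_{k+1}=\mathcal R_mZ_{k+1}$. Since $\mathcal R_m$ is Lipschitz, $e_{k+1}\leq Ce_k$. The number $N$ is fixed, so for small $\delta$ the construction reaches $t_N^+$, and $e_k\leq C_\eta\delta$ for all $k$.

\smallskip\noindent\textbf{Step 3: The final state is potential.}
Let $x(t)$, $0\le t\le t_N$, be a particle path of $u$. Suppose that it stays in $\{\ell<4\}$. There $|u-\bar u|\leq C_\eta\delta$, by \eqref{agree} and Lemma \ref{local}(2). By Gronwall's lemma, $x(t)$ stays within $C'_\eta\delta$ of a trajectory of $\bar u$. For small $\delta$ this contradicts Proposition \ref{return}(3).

Every path therefore visits $\{\ell\geq4\}$. Since $|u|\leq2$, the function $\ell$ varies along the path by at most $1$ in one time step. Hence $\zeta(x(t_k))=1$ for some $k\geq1$. At time $t_k^+$ this particle has $S=S_*$ and $\alpha=0$. It keeps these values between the jumps by \eqref{clean}, and across them by \eqref{reset}. The paths fill $\overline\cO$ at time $t_N$, so $U(t_N^+)$ is a potential state.

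\smallskip\noindent\textbf{Step 4: Conclusion.}
The state $U(t_N^+)$ is compatible, and for small $\delta$,
\[
\|U(t_N^+)-U_*\|_m\leq\tfrac12\epsilon_*+C_\eta\delta\leq\epsilon_* .
\]
We continue with the flow given by Proposition \ref{null}. The restriction of the whole construction to $\Omega$ has no jump, and it steers $U_0$ to $U_*$.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{main}]
The equations and the compatibility conditions are invariant under $(p,u,S)(t)\mapsto(p,-u,S)(T-t)$. By Proposition \ref{torest}, every compatible state near a rest state can therefore be steered to it and reached from it.

Rest states are compatible. Hence the relation ``each can be steered to the other'' is an equivalence relation on rest states whose classes are open. The set of rest states is connected, so there is only one class.

We now steer $U_0$ to $V_0$, then $V_0$ to $V_1$, and finally $V_1$ to $U_1$. The total time $T_*$ does not depend on $U_0$ and $U_1$. Any longer time is obtained by waiting at $V_0$.
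\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
For constant states, write $V\to V'$ if \eqref{euler} has a smooth solution $\underline U$ on some $[0,\tau]\times\R^d$ that equals $V$ in $\Omega$ at $t=0$ and $V'$ in $\Omega$ at $t=\tau$. We require $\underline U$ to have bounded derivatives and to take values in a compact set of states.

In that case, any datum $U_0$ close enough to $V$ in $H^m(\Omega)$ can be steered in time $\tau$ to within $C\|U_0-V\|_{H^m(\Omega)}$ of $V'$. Indeed, we extend $U_0-V$ to $H^m(\R^d)$ and solve the symmetric hyperbolic Cauchy problem for $U-\underline U$; see \cite{Kato}. Zero is a solution of this problem, so the $H^m$ energy estimate gives existence on $[0,\tau]$ for small data, with the stated bound.

Let $V$ have velocity $u\neq0$. Since $d\geq2$, there is a unit vector $n$ with $0<u\cdot n<c$. Near $V$, the matrix $\sum_jn_jA_j$ has a smooth basis of eigenvectors $r_1,\dots,r_{d+2}$. Its eigenvalues $\lambda_j\in\{u\cdot n,\ u\cdot n\pm c\}$ are bounded away from zero.

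Denote by $e^{sr_j}$ the flow of $r_j$ in state space. For $\tilde V$ near $V$, the simple wave $\underline U=e^{z(t,x\cdot n)r_j}\tilde V$ solves \eqref{euler} provided that
\[
\partial_tz+\lambda_j(e^{zr_j}\tilde V)\,\partial_yz=0 .
\]
Take $z(0)=sz_0$, where $z_0$ is smooth, equal to $0$ on $\Omega$ and downstream of it, and equal to $1$ far upstream. Here upstream and downstream refer to the sign of $\lambda_j$. The transition layer crosses $\Omega$ in a time that is bounded for small $s$, whereas $z$ stays smooth for a time at least of order $1/|s|$. Hence $\tilde V\to e^{sr_j}\tilde V$ for all small $s$ of either sign.

By the inverse function theorem, every state near $V$ has the form $e^{s_{d+2}r_{d+2}}\cdots e^{s_1r_1}V$ with small $s_j$. It is thus linked to $V$ by finite chains of arrows in both directions. The set of constant states with $u\neq0$ is connected because $d\geq2$, so any two of them are linked.

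Consequently, if $V_0$ is not at rest, a chain leads from $V_0$ to a constant state within $\delta/2$ of $U_*$, with $\delta$ as in Proposition \ref{torest}. All data close enough to $V_0$ can then be steered to $U_*$ in a fixed time. If $V_0$ is at rest, the same holds by Theorem \ref{main}. We treat the target by time reversal, and wait at $U_*$ in between.
\end{proof}

\appendix
\section{Two technical lemmas}

\begin{proof}[Proof of Lemma \ref{restore}]
We first construct bounded liftings $R_j:H^{r-j-1/2}(\partial\cO)\to H^r(\cO)$, for integers $r>j\geq1$, with two properties.
\begin{enumerate}
\item[(a)] On $\partial\cO$, all derivatives of $R_jg$ of order less than $j$ vanish, and $\partial_\nu^jR_jg=g$.
\item[(b)] If $s\in[0,5]$ and $g=0$ on $\partial\cO\cap\{\ell<s\}$, then $R_jg=0$ in $\{\ell<s\}$.
\end{enumerate}
Cover $\partial\cO$ by finitely many charts $(y',y_d)$ in which $y_d$ is the distance to $\partial\cO$. Near boundary points with $0\leq\ell\leq5$ we may take $y_1=\ell$. We choose the other charts inside $\{\ell<0\}$ or $\{\ell>5\}$. After a partition of unity, we use the standard lifting
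\[
\frac{(-y_d)^j}{j!}\int_{\R^{d-1}}\varrho(z)\,g(y'-y_dz)\,dz ,
\]
multiplied by a cutoff supported in the chart and equal to $1$ near the support of $g$. We take the mollifier $\varrho$ with integral one and with support in $\{z_1>0\}$. Boundedness and (a) follow by Fourier transform in $y'$. The choice of support gives (b).

We now enforce the conditions $u^{[k]}\cdot\nu=0$ successively, for $k=0,\dots,m-1$. At step $k$ we add to the current state
\[
U'=(0,\nabla R_{k+1}g,0)\quad(k\text{ even}),\qquad U'=(R_kg,0,0)\quad(k\text{ odd}),
\]
with $g\in H^{m-k-1/2}(\partial\cO)$. For $k=0$ we take $g=-u\cdot\nu$.

For $k\geq1$, the derivatives of $U'$ of order less than $k$ vanish on $\partial\cO$, so the earlier conditions are preserved. The expression $U^{[k]}$ is affine in the derivatives of order $k$, and its trace changes by
\[
\Big(-\sum_j\nu_jA_j(U)\Big)^k\partial_\nu^kU' .
\]
Since $u\cdot\nu=0$, the matrix $\sum_j\nu_jA_j(U)$ acts on the pressure and the normal velocity as
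\[
\begin{pmatrix}0&\rho c^2\\ 1/\rho&0\end{pmatrix},
\]
whose square is $c^2I$. Hence $u^{[k]}\cdot\nu$ changes by $c^kg$ for even $k$, and by $-c^{k-1}g/\rho$ for odd $k$. We take $g=-c^{-k}u^{[k]}\cdot\nu$ in the first case and $g=\rho c^{1-k}u^{[k]}\cdot\nu$ in the second.

By \eqref{product} and the trace theorem, each step is Lipschitz near $U_*$ in $H^m$. Each step fixes compatible states, and in the situation of (3) it leaves the state unchanged in $\{\ell<s\}$, by (b). The composition of the $m$ steps is $\mathcal R_m$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{local}]
The argument is the usual one for the Euler equations in a bounded domain \cite{Schochet}. Write \eqref{euler} as $A_0(U)D_tU+\mathcal DU=0$, where
\[
A_0=\operatorname{diag}\big(1/(\rho c^2),\rho I,1\big),\qquad \mathcal DU=(\nabla\cdot u,\nabla p,0).
\]
Suppose that, on a subinterval of $[0,3]$ starting at $0$, both $U$ and $\widehat U$ lie within a small $\epsilon$ of $U_*$ in $\W^m$, and that $\|\widehat U-U_*\|_{\W^{m+1}}\leq1$. The difference $Y=U-\widehat U=(q,w,\sigma)$ satisfies $w\cdot\nu=0$ and
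\begin{equation}\label{diff}
A_0(U)D_tY+\mathcal DY=G,
\end{equation}
where
\[
G=\big(A_0(\widehat U)-A_0(U)\big)\partial_t\widehat U+\sum_j\big(A_0(\widehat U)\hat u_j-A_0(U)u_j\big)\partial_j\widehat U .
\]
By \eqref{product}, $\tn G_m\leq C\tn Y_m$ and $\tn G_{m-1}\leq C\epsilon\tn Y_m$. Set
\[
Q=\sum_{k\leq m}\|\partial_t^kY\|_0+\tn{\operatorname{curl}w}_{m-1}+\tn\sigma_m .
\]

We apply $\partial_t^k$ to \eqref{diff} and take the scalar product with $\partial_t^kY$. There is no boundary term, and the commutators are $O(\tn Y_m)$ in $L^2$. For $k=m$ the computation is justified by mollification in time.

Next we divide the velocity equation by $\rho$ and take its curl. Together with the entropy equation, this gives
\[
\tn{D_t\operatorname{curl}w}_{m-1}+\tn{D_t\sigma}_m\leq C\tn Y_m .
\]
Since $u$ is tangent to $\partial\cO$, the transport estimates apply, and altogether
\[
Q(t)^2\leq CQ(0)^2+C\int_0^t\tn{Y(s)}_m^2\,ds .
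\]

It remains to bound $\tn Y_m$ by $Q$. By \eqref{diff},
\[
\tn{\mathcal DY+A_0(U_*)\partial_tY}_{m-1}\leq C\epsilon\tn Y_m .
\]
We combine this with the div--curl estimate
\begin{equation}\label{divcurl}
\|z\|_{j+1}\leq C\big(\|\nabla\cdot z\|_j+\|\operatorname{curl}z\|_j+\|z\|_0\big)\qquad(z\cdot\nu=0).
\end{equation}
For $k+j\leq m-1$ we obtain
\[
\|\partial_t^kY\|_{j+1}\leq C\big(\|\partial_t^{k+1}Y\|_j+Q+\epsilon\tn Y_m\big).
\]
Induction on $j$ gives $\tn Y_m\leq CQ$ for small $\epsilon$. By Gronwall's lemma and the Lipschitz property of $U\mapsto U^{[k]}$,
\[
\tn{Y(t)}_m\leq C\tn{Y(0)}_m\leq C\|Y(0)\|_m .
\]
With $\widehat U=U_*$, this estimate, local existence and a continuity argument prove (1). After decreasing $\epsilon_m$, the same estimate proves (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLR} {\sc C.~Bardos, G.~Lebeau and J.~Rauch}, {\em Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim., 30 (1992), pp.~1024--1065.

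\bibitem{BHV} {\sc E.~Bocchi, J.~He and G.~Vergara-Hermosilla}, {\em Well-posedness of a nonlinear shallow water model for an oscillating water column with time-dependent air pressure}, J. Nonlinear Sci., 33 (2023), Paper No.~103.

\bibitem{BC} {\sc A.~Bressan and G.~M. Coclite}, {\em On the boundary control of systems of conservation laws}, SIAM J. Control Optim., 41 (2002), pp.~607--622.

\bibitem{Coron} {\sc J.-M. Coron}, {\em On the controllability of 2-D incompressible perfect fluids}, J. Math. Pures Appl., 75 (1996), pp.~155--188.

\bibitem{CBA} {\sc J.-M. Coron, G.~Bastin and B.~d'Andr\'ea-Novel}, {\em Dissipative boundary conditions for one-dimensional nonlinear hyperbolic systems}, SIAM J. Control Optim., 47 (2008), pp.~1460--1498.

\bibitem{CGW} {\sc J.-M. Coron, O.~Glass and Z.~Wang}, {\em Exact boundary controllability for 1-D quasilinear hyperbolic systems with a vanishing characteristic speed}, SIAM J. Control Optim., 48 (2009), pp.~3105--3122.

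\bibitem{EGG} {\sc S.~Ervedoza, O.~Glass and S.~Guerrero}, {\em Local exact controllability for the two- and three-dimensional compressible Navier--Stokes equations}, Comm. Partial Differential Equations, 41 (2016), pp.~1660--1691.

\bibitem{Glass3D} {\sc O.~Glass}, {\em Exact boundary controllability of 3-D Euler equation}, ESAIM Control Optim. Calc. Var., 5 (2000), pp.~1--44.

\bibitem{Glass07} {\sc O.~Glass}, {\em On the controllability of the 1-D isentropic Euler equation}, J. Eur. Math. Soc., 9 (2007), pp.~427--486.

\bibitem{Glass14} {\sc O.~Glass}, {\em On the controllability of the non-isentropic 1-D Euler equation}, J. Differential Equations, 257 (2014), pp.~638--719.

\bibitem{HT} {\sc M.~Herty and F.~Thein}, {\em Stabilization of a multi-dimensional system of hyperbolic balance laws}, arXiv:2207.12006.

\bibitem{Ikawa} {\sc M.~Ikawa}, {\em A mixed problem for hyperbolic equations of second order with non-homogeneous Neumann type boundary condition}, Osaka J. Math., 6 (1969), pp.~339--374.

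\bibitem{Kato} {\sc T.~Kato}, {\em The Cauchy problem for quasi-linear symmetric hyperbolic systems}, Arch. Rational Mech. Anal., 58 (1975), pp.~181--205.

\bibitem{LTZ} {\sc I.~Lasiecka, R.~Triggiani and X.~Zhang}, {\em Nonconservative wave equations with unobserved Neumann B.C.: global uniqueness and observability in one shot}, Contemp. Math., 268 (2000), pp.~227--325.

\bibitem{LiRao} {\sc T.-T. Li and B.-P. Rao}, {\em Exact boundary controllability for quasi-linear hyperbolic systems}, SIAM J. Control Optim., 41 (2003), pp.~1748--1755.

\bibitem{Morawetz} {\sc C.~S. Morawetz}, {\em The decay of solutions of the exterior initial-boundary value problem for the wave equation}, Comm. Pure Appl. Math., 14 (1961), pp.~561--568.

\bibitem{Nersisyan} {\sc H.~Nersisyan}, {\em Controllability of the 3D compressible Euler system}, Comm. Partial Differential Equations, 36 (2011), pp.~1544--1564.

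\bibitem{Oseledets} {\sc V.~I. Oseledets}, {\em On a new way of writing the Navier--Stokes equation. The Hamiltonian formalism}, Russian Math. Surveys, 44 (1989), pp.~210--211.

\bibitem{Russell} {\sc D.~L. Russell}, {\em Controllability and stabilizability theory for linear partial differential equations: recent progress and open questions}, SIAM Rev., 20 (1978), pp.~639--739.

\bibitem{Schochet} {\sc S.~Schochet}, {\em The compressible Euler equations in a bounded domain: existence of solutions and the incompressible limit}, Comm. Math. Phys., 104 (1986), pp.~49--75.

\bibitem{Yang} {\sc H.~Yang}, {\em Boundary stabilization of multi-dimensional first-order quasilinear hyperbolic systems}, arXiv:2610.13577.

\bibitem{Yao} {\sc P.-F. Yao}, {\em Boundary controllability for the quasilinear wave equation}, Appl. Math. Optim., 61 (2010), pp.~191--233.

\bibitem{ZhouLei} {\sc Y.~Zhou and Z.~Lei}, {\em Local exact boundary controllability for nonlinear wave equations}, SIAM J. Control Optim., 46 (2007), pp.~1022--1051.

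\end{thebibliography}

\end{document}
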